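\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Theoremx}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}\newcommand{\KK}{\mathcal K}\newcommand{\GG}{\mathcal G}
\newcommand{\qq}{\mathfrak q}\newcommand{\nn}{\mathfrak n}\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\SL}{SL}
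\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Tate conjectures and $\mathcal L$-invariants]
{The $p$-adic Tate conjecture for abelian varieties of $\mathrm{GL}_2$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gregory and Liedtke disproved Raskind's $p$-adic Tate conjecture for varieties
with totally degenerate reduction. We prove that it does hold, in every
codimension, for abelian varieties of $\GL_2$-type that come from number fields.
In particular, a newform of weight two that is Steinberg at $p$ is determined up
to twist by its $\LL$-invariant. Hence the conjectured non-vanishing of
$\LL$-invariants in weight two holds for each $p$, with at most one exception up
to twist. The proof is a transcendence argument on orthogonal Shimura varieties
of large dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\QQ_p$. A smooth and proper variety $X$ over $K$
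has cycle class maps
\begin{equation}\tag{$\star$}\label{cyc}
 \mathrm{CH}^i(X)\otimes\QQ_p\longrightarrow
 H^{2i}_{\text{\'et}}(X_{\overline K},\QQ_p(i))^{G_K},
\end{equation}
and for abelian varieties $A$ and $B$ over $K$, there is the related injection
\begin{equation}\tag{$\star\star$}\label{hom}
 \Hom(A,B)\otimes\ZZ_p\longrightarrow\Hom_{G_K}(T_pA,T_pB).
\end{equation}

\subsection{Raskind's conjecture}
Raskind \cite{Ras} conjectured that \eqref{cyc} is surjective if $X$ has totally
degenerate reduction. For a variety over a number field, this is much stronger
than the Tate conjecture, since one decomposition group has to detect all
algebraic classes. The model is the isogeny theorem of Serre and Tate for Tate
curves, see \cite[A.1.4]{Se} and \cite[\S4]{RX}.

Gregory and Liedtke \cite{GL} verified the conjecture for divisors on abelian
varieties isogenous to products of Tate curves, and they refuted it for abelian
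surfaces. Their counter-examples are obtained by choosing $p$-adic periods freely.
This leaves the question of what survives for the varieties that motivate the
conjecture, namely those defined over number fields.

\subsection{Abelian varieties of $\GL_2$-type}
We say that $A$ is of \emph{$\GL_2$-type} if its geometric endomorphism algebra
contains a commutative semi-simple subalgebra of dimension $\dim A$.

\begin{Theoremx}[Theorem \ref{tate}]
Let $A$ and $B$ be totally degenerate abelian varieties of $\GL_2$-type over $K$
that are definable over $\Qb$. Then \eqref{hom} is bijective. Moreover,
\eqref{cyc} is surjective for all $i$ if $X$ is a product of such abelian
varieties and of curves with such Jacobians.
\end{Theoremx}

This applies to $J_0(p)$, to the powers of $X_0(p)$, and to products of Shimura
curves over $\QQ$ at a prime of \v Cerednik--Drinfeld uniformisation. Neither
definability over $\Qb$ nor the $\GL_2$-type assumption can be dropped, see
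Remark \ref{sharp}.

\subsection{$\LL$-invariants}
Let $F$ be a totally real field of degree $d$. A totally degenerate abelian
variety $A$ of dimension $d$ with real multiplication by $F$ has one
$\LL$-invariant $\LL_\sigma(A)\in\Qb_p$ for each embedding $\sigma:F\to\Qb$.
Over $\Qb_p$, these $d$ numbers can be prescribed at will, and together they
determine the isogeny class. Our main result is that over $\Qb$, each one of them
does.

\begin{Theorem}\label{main}
Let $A$ and $B$ be abelian varieties over $\Qb$ with real multiplication by $F$
that are totally degenerate over $\Qb_p$. If $\LL_\sigma(A)=\LL_\sigma(B)$ for
one $\sigma$, then $A$ and $B$ are $F$-linearly isogenous.
\end{Theorem}

Theorems on logarithms of algebraic numbers do not apply here, because the
multiplicative periods are transcendental already for $d=1$ \cite{BDGP}.

\subsection{Modular forms}
Let $\mathcal N_p$ be the set of newforms of weight two whose level is divisible
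by $p$ exactly once and whose character $\varepsilon$ is unramified at $p$. Mazur,
Tate, and Teitelbaum \cite{MTT} attached an invariant $\LL(f)\in\Qb_p$ to such a
form. It is conjectured never to vanish, see \cite{Gr}. For elliptic curves, this
follows from the theorem of Barr\'e-Sirieix, Diaz, Gramain, and Philibert
\cite{BDGP}. We know of no earlier general result for forms whose abelian variety
has no elliptic factor over $\Qb$.

\begin{Theoremx}[Theorem \ref{forms}]
Two forms in $\mathcal N_p$ have the same $\LL$-invariant if and only if they are
twists of each other. In particular, $\LL(f)\neq0$ for all $f\in\mathcal N_p$, of
all levels, outside at most one twist class.
\end{Theoremx}

We do not exclude this one class, although we show that it would have to satisfy
$a_n^2/\varepsilon(n)\in\QQ_p$ for all $n$ prime to the level. Suppose that $f$
lies outside it, that $p\geq5$, $\varepsilon=1$, $a_p=1$, and that $L(f,1)\neq0$.
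Then the formula of Greenberg and Stevens \cite{GS} shows that the exceptional
zero of $L_p(f,s)$ is simple.

\subsection{The method}
We use Baker's method \cite{BW}, with Hecke translates in place of division
points. Hecke translates and $q$-expansions are also the tools of \cite{BDGP}.
To obtain enough translates of small degree, we embed the square of the Hilbert
modular variety into an orthogonal Shimura variety of dimension $d(n+2)$. Such
enlargements are familiar from Zarhin's trick and from Borcherds' embedding trick.
The degree of a translate of $(A,B)$ is then bounded by a power of its level, and
the exponent does not depend on $n$.

If $\LL_\sigma(A)=\LL_\sigma(B)$, then the rational points of an $n$-dimensional
sphere give translates on a single leaf of an algebraic foliation. We construct a
modular form that vanishes to high order along the leaves at all translates of
small level. A Schwarz lemma spreads this vanishing along the spheres. If $A$ and
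$B$ are not isogenous, then the Galois group carries it to new spheres. After a
bounded number of steps, the form has too many zeros.

\subsection{Organisation}
Section \ref{gen} collects background. In Section \ref{orth}, we pass to
orthogonal groups, and in Section \ref{lat}, we find the required points on
spheres. Section \ref{proof} proves Theorem \ref{main}, and Section \ref{app}
deduces the other two theorems.

\section*{Notations and Conventions}
We fix embeddings of $\Qb$ into $\CC$ and into $\Qb_p\subset\CC_p$. We normalise
$\nu_p(p)=1$, $|p|_p=p^{-1}$, and $\log_p(p)=0$, and we put $\ee(t)=e^{2\pi it}$.
The ring of integers of $F$ is $\OO$, its different is $\mathfrak d$, and
$F'\subset\Qb$ is its Galois closure. For $t\in F$, we let $|t|$ be the largest
absolute value of a conjugate. The absolute logarithmic height is denoted by $h$.
\emph{Real multiplication} means an action of $F$ up to isogeny, with
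$[F:\QQ]=\dim A$.

\section{Generalities}\label{gen}
This section recalls the results on uniformisation, Hilbert modular forms, and
Galois images that we need.

\subsection{Uniformisation}
An abelian variety $A$ is \emph{totally degenerate} if over $\Qb_p$ it is the
quotient of a torus by a lattice. Let $X_A$ be the rational cocharacter group of
this torus. Then $\nu_p$ maps the lattice onto a lattice in $X_A$, and we put
\[ \LL(A)=\log_p\circ\,\nu_p^{-1}\in\End(X_A)\otimes\Qb_p. \]
By \cite[Proposition 4.14]{GL},
\begin{equation}\label{gl}
 \Hom(A,B)\otimes\QQ=\{u\in\Hom(X_A,X_B)\mid u\LL(A)=\LL(B)u\}.
\end{equation}
If both uniformisations are split over $K$, then $\Hom_{G_K}(V_pA,V_pB)$ is given
by the same formula with coefficients in $\QQ_p$ \cite[Proposition 4.16]{GL}.
If $A$ has real multiplication, then $\LL(A)\in F\otimes\Qb_p$, and its components
are the $\LL_\sigma(A)$. Thus Theorem \ref{main} is clear for $d=1$, and we assume
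$d\geq2$ in its proof.

\subsection{Values of Hilbert modular forms}
Let $A$ be as in Theorem \ref{main}. A \emph{period} of $A$ is a homomorphism
$q_A:F\to\Qb_p^\times$ with
\[ \nu_p(q_A(t))=\Tr(t),\qquad \log_p(q_A(t))=\Tr(t\LL(A)). \]
Periods exist because the roots of unity form a divisible group. A period defines
an abelian variety $\Hom(\mathfrak d^{-1},\mathbb G_m)/\OO$, which is $F$-linearly
isogenous to $A$ by \eqref{gl} and therefore descends to $\Qb$. Once $q_A$ is
chosen, we replace $A$ by this variety. Let $E$ be a number field over which $A$,
its endomorphisms, and its polarisations are defined.

\begin{Proposition}\label{hilb}
There are $\Omega\in\Qb_p^\times$, $\tau_A\in\mathfrak H^d$, and a basis of the
Tate module, giving $\rho_A:G_E\to\GL_2(\widehat\OO)$, with the following
properties. Let $\psi=\sum a_\mu\ee(\Tr\mu\tau)$ be a Hilbert modular form of
parallel weight $k$ and principal level $N\geq3$, with coefficients in a number
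field.
\begin{enumerate}
\item The series $\psi[A]:=\Omega^{-k}\sum a_\mu q_A(\mu)$ converges to an
algebraic number.
\item If $s\in G_E$ fixes $\ee(1/N)$ and all $a_\mu$, then
$s(\psi[A])=(\psi|\delta)[A]$ for any $\delta\in\SL_2(\OO)$ with
$\delta\equiv\rho_A(s)^{-1}\bmod N$.
\item There are $\delta\in\SL_2(\OO)$ and $c\in\CC^\times$, depending only on $N$,
with $\psi[A]=c^k\psi(\delta\tau_A)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
This is the algebraic theory of \cite[\S\S4--6]{Rap} and \cite[\S1]{Ka}. By the
$q$-expansion principle, $\psi$ is a section of a power of the Hodge line bundle on
the moduli scheme over $\QQ(\ee(1/N),a_\mu)$. Its Fourier series is its value on the
Tate object. Along $q_A$, this object specialises to $A$, with a level structure
and with the volume form of the torus. The latter is proportional to an
$E$-rational volume form on $A$, which defines $\Omega$. So $\psi[A]$ is the value
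of $\psi$ on a triple defined over $\Qb$, which gives (1). The element $s$ moves
only the level structure, which gives (2). Complex uniformisation of the same
triple gives (3).
\end{proof}

\begin{Lemma}\label{big}
Suppose that $A$ and $B$ are not $F$-linearly isogenous. If $\ell$ is large and
$\lambda\mid\ell$ is a prime of $F$ with $F_\lambda=\QQ_\ell$, then the image of
$G_{E(\mu_{\ell^\infty})}$ on $T_\lambda A\oplus T_\lambda B$ is $\SL_2(\ZZ_\ell)^2$.
\end{Lemma}

\begin{proof}
The algebraic monodromy groups of $V_\lambda A$ and $V_\lambda B$ are reductive
\cite{Fa}. Inertia at $p$ supplies non-trivial unipotent elements, so each group
contains $\SL_2$. Suppose that the joint group does not contain $\SL_2^2$. Both
determinants are cyclotomic, so by Goursat's lemma the two representations are
isomorphic on an open subgroup. Then \cite{Fa} gives a non-zero $F$-linear
homomorphism, which is an isogeny by \eqref{gl}, a contradiction.

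For large $\ell$, the Galois image contains the image of a hyperspecial subgroup
of the simply connected cover of the derived monodromy group
\cite[Th\'eor\`eme 2]{Wi}, see also \cite[Theorem 1.3]{HL}. So the image of $G_E$
contains $\SL_2(\ZZ_\ell)^2$. This group is perfect, and the claim follows.
\end{proof}

\subsection{A Schwarz lemma}
The next lemma is a variant of results of Serre and Robba, see \cite{Ro}.

\begin{Lemma}\label{schwarz}
Let $\Phi$ be analytic on the closed polydisc of radius $p$ in $\CC_p^t$, with
$|\Phi|_p\leq1$. Suppose that a proportion $\geq c$ of the classes in
$\ZZ_p^t/p^a\ZZ_p^t$ contain a zero of $\Phi$ of order $\geq k$. Then
$|\Phi(0)|_p\leq p^{-ckp^a}$.
\end{Lemma}

\begin{proof}
Assume $\Phi\neq0$. Define the degree of a ball $x+p^j\ZZ_p^t$ to be the degree of
the reduction of $\Phi(x+p^jz)$, scaled to have Gauss norm one. The degree of each
of the $p^t$ maximal sub-balls is at most the multiplicity of this reduction at the
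corresponding point of $\mathbb F_p^t$. These multiplicities add up to at most
$p^{t-1}$ times the degree, by the Schwartz--Zippel lemma with multiplicities
\cite{DKSS}. So the average degree drops by a factor of at least $p$ at each
subdivision. A ball containing a zero of order $k$ has degree $\geq k$. Hence
$\ZZ_p^t$ has degree $\geq ckp^a$. Finally, the coefficients of $\Phi$ in degree $j$
have absolute value $\leq p^{-j}$.
\end{proof}

\section{A translation to orthogonal groups}\label{orth}
Until the end of Section \ref{proof}, we assume that $(A,B,\sigma)$ is a
counter-example to Theorem \ref{main}. Thus $\LL^-:=(\LL(A)-\LL(B))/2$ has
$\sigma$-component zero. Since $\Qb_p^\times$ is divisible, we can choose periods with
\begin{equation}\label{ratio}
 q_A(t)/q_B(t)=\exp\Tr(2t\LL^-)\quad\text{for all $p$-adically small }t\in F.
\end{equation}
Let $n$ be a large integer, to be fixed in terms of $F$ alone. Constants implied
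by $\ll$ and $O$ may depend on all the fixed data of this section, including $n$.

\subsection{Setup}
Let $V=\mathrm{Mat}_2(F)$ with the quadratic form $Q=\det$, and let $W=F^n$ with
the sum of squares. We write $Q(x)=(x,x)$. Put $V_0=\mathrm{Mat}_2(\OO)$,
$W_0=\OO^n$, and $L_0=V_0\oplus W_0$. In terms of matrix units, let
\[ e=-E_{11},\quad e'=E_{22},\quad x_1=E_{12},\quad x_2=E_{21},\quad
 \eta=x_1+x_2,\quad \xi=x_1-x_2, \]
so that $Q(\eta)=-1$ and $Q(\xi)=1$. We also need
\[ U=V\cap\xi^\perp,\qquad W^+=F\xi\oplus W,\qquad S=F\eta\oplus W^+,\qquad
 S_0=S\cap L_0. \]
Let $C\subset S\otimes\mathbb R$ be the component containing $\eta$ of the cone of
totally negative vectors. The tube domain $\mathcal D=S\otimes\mathbb R+iC$ has
dimension $r=d(n+2)$. The group $G=\Spin(V\oplus W)$ acts on it by
\[ g\,\omega(z)=j(g,z)\,\omega(gz),\qquad \omega(z)=e'+z+Q(z)e, \]
and in weight $k$ we put $(\phi|g)(z)=\Nm j(g,z)^{-k}\phi(gz)$. On the points
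$\tau_1x_1+\tau_2x_2$, this is the usual action of $\Spin(V)=\SL_2^2$ on
$\mathfrak H^d\times\mathfrak H^d$.

The spin representation embeds $\mathcal D$ equivariantly into a Siegel half space
\cite[Chapter IV]{Sa}. The embedding is induced by an injective $\QQ$-linear map
$\iota$ from $S$ to symmetric matrices. Explicitly, choose anticommuting symmetric
involutions $J_0,\dots,J_n$ over $\ZZ$, and send $t\eta+t_0\xi+(t_1,\dots,t_n)$ to the
trace form of $t+\sum t_iJ_i$. Siegel modular forms pull back to modular forms in
the above sense.

\subsection{Modular forms and the foliation}
Let $\Gamma=G(F)\cap\prod_\qq\KK_\qq$, where $\KK_\qq$ is open in the stabiliser of
$L_{0,\qq}$ and equal to it for almost all $\qq$. A modular form for $\Gamma$ has an
expansion $\sum a_\mu\ee(\mu(z))$. Here, $\mu$ runs through the elements of a
fixed lattice $\Xi\subset\Hom_\QQ(S,\QQ)$ that are non-negative on $C$. Given $k_0$,
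let $R_k$ be the space of forms of weight $kk_0$ whose coefficients lie in $F'$ and
have bounded denominators, and put $R=\bigoplus R_k$.

\begin{Lemma}\label{ring}
One can choose $\Gamma$ and $k_0$ such that the following holds.
\begin{enumerate}
\item There is a finite set $\Theta\subset R_1$ that immerses $\mathcal D$ into
projective space, and $R$ is a finite $F'[\Theta]$-module.
\item There are $\vartheta_0,\dots,\vartheta_r\in R_1$ with coefficients in $\ZZ$,
such that $\vartheta_i$ is $\ee(\mu_i(z))$ plus terms with $\mu(\eta)>\mu_i(\eta)$.
Here, $\mu_0=0$, and $\mu_1,\dots,\mu_r$ are linearly independent.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Theta$ consist of the pull-backs of the monomials of degree $8$ in the theta
constants with half-integral characteristics. These immerse the Siegel half space
and have no common zero on the Satake compactification \cite[Chapter V]{Ig}. For
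small $\Gamma$, the elements of $\Theta$ are therefore sections without common zero
of an ample line bundle on the Baily--Borel compactification of
$\Gamma\backslash\mathcal D$. So the ring of complex modular forms is finite over
$\CC[\Theta]$. It contains $R\otimes_{F'}\CC$, and (1) follows.

Since $\iota$ is injective, there are integral vectors $b_1,\dots,b_r$ such that the
linear forms $z\mapsto b_i^t\iota(z)b_i$ are independent. Put $b_0=0$, and let
$\vartheta_i$ be the eighth power of $\sum_{x\equiv b_i\bmod c}\ee(x^t\iota(z)x)$. For
large $c$, the vector $b_i$ is the unique shortest one in its class with respect to
$\iota(\eta)$. This gives (2).
\end{proof}

Let $\mathcal F\subset S\otimes_\QQ F'$ be the subspace of vectors with
$\sigma$-component zero. It has dimension $r-n-2$. Since $G(F)$ preserves each factor
of $\mathcal D$, the projection $\pr_{\mathcal F}$ is an invariant endomorphism of the
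tangent bundle. Normalise $\mathrm d\,\ee(\mu)=\mu\,\ee(\mu)$. Given
$\theta_0,\dots,\theta_r\in\Theta$ and $\phi\in R_k$, put
\[ \nabla\phi=\theta_0\,\mathrm d\phi-k\phi\,\mathrm d\theta_0,\qquad
 \Delta=\det(\nabla\theta_1,\dots,\nabla\theta_r). \]
Let $\Delta_i\phi$ be this determinant with $\nabla\theta_i$ replaced by
$\nabla\phi\circ\pr_{\mathcal F}$. Both determinants are modular forms of weight
$\equiv n+2\bmod k_0$. Hence $\Delta^{k_0-1}\Delta_i$ is a homogeneous derivation of
$R$. We call these finitely many operators the \emph{basic derivations}. They
differentiate only along $\mathcal F$, and Cramer's rule gives
\begin{equation}\label{cramer}
 \Delta\cdot(\nabla\phi\circ\pr_{\mathcal F})=\textstyle\sum_i(\Delta_i\phi)\nabla\theta_i.
\end{equation}

\subsection{Hecke translates}
Let $m$ be a high power of the product of $2p$ and of the primes below those $\qq$
where $\KK_\qq$ is not the full stabiliser. Precisely, we require for all $\qq$:
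\begin{itemize}
\item $\KK_\qq$ contains the translations by $mS_0$, and the elements of
$\SL_2(\OO_\qq)^2$ that are $\equiv1\bmod m$;
\item every $x\in\OO_\qq\xi\oplus W_{0,\qq}$ with $Q(x)=1$ and $x\equiv\xi\bmod m$
lies in the orbit of $\xi$ under $\KK_\qq\cap\Spin(W^+)$.
\end{itemize}
We also take $\nu_p(m)$ large enough for the proof of Lemma \ref{leaf}. Choose $E$
such that it contains $F'(\mu_m)$ and such that $A[m]$ and $B[m]$ are $E$-rational.
Then choose a prime $\ell\equiv1\bmod m$ that splits completely in the ray class
field of $F$ modulo $m$, and to which Lemma \ref{big} applies. The group
$\GG=G_{E(\mu_{\ell^\infty})}$ acts on $V_0\otimes\ZZ_\ell$ through
$(\rho_A,\rho_B)$, and we let it act trivially on $W$.

Put $\Gamma'=G(F)\cap\prod_{\qq\nmid\ell}\KK_\qq$. For $g\in\Gamma'$, the lattice
$L(g)=g^{-1}L_0$ is self-dual at $\ell$ and equals $L_0$ elsewhere. We identify such
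lattices with their completions at $\ell$.

Let $P'\subset\Gamma'$ be the stabiliser of $Fe$. We claim that $\Gamma'=\Gamma P'$.
Given $g$, there is an $\ell$-unit $c\equiv1\bmod m$ such that $cge$ is primitive in
$L_0$. The element $(\mathrm{diag}(c,c^{-1}),1)\in P'$ maps $e$ to $ce$. So $cge$ lies
in $G(F)e$ and in every $\KK_\qq e$. Strong approximation for the stabiliser
$\Spin(S)\ltimes S$ of $e$ gives $cge\in\Gamma e$, which proves the claim.

For $g\in\Gamma'$ and $\phi\in R_k$, restrict $\phi|g$ to
$\mathfrak H^d\times\mathfrak H^d$, and apply Proposition \ref{hilb} in both variables.
We define a homomorphism $y_g:R\to\Qb$ by
\[ \phi(y_g)=(\phi|g)[A,B]\big/(\vartheta_0|g)[A,B]^k. \]
It depends only on $L(g)$, and only up to the action of $\Gamma'\cap\Spin(W)$.

To compute it, assume that $g\in P'$, say $ge=ce$. Then $g$ acts on $\mathcal D$ by
$z\mapsto\alpha z+b$, where $\alpha=c\,\pr_S\circ g$ and $b=c\,\pr_S(ge')$. For
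$\mu\in\Hom_\QQ(S,\QQ)$, write $\mu(tx_i)=\Tr(t\mu^{(i)})$, and put
\[ q(\mu)=q_A(\mu^{(1)})\,q_B(\mu^{(2)}),\qquad
 u_g(\mu)=\ee(\mu(b))\,q(\mu\circ\alpha),\qquad
 \phi(u_g)=\textstyle\sum a_\mu u_g(\mu). \]
We have $\nu_p(u_g(\mu))=\mu(\alpha\eta)$ with $\alpha\eta\in C$. So the series
converges, and
\begin{equation}\label{value}
 |\vartheta_0(u_g)|_p=1,\qquad \phi(y_g)=\phi(u_g)/\vartheta_0(u_g)^k.
\end{equation}
In particular, $y_g$ is well-defined. We say that $\phi$ has \emph{order $\geq T$
at $y_g$} if $D\phi(y_g)=0$ for every product $D$ of fewer than $T$ basic derivations.

\begin{Proposition}\label{points}
Let $N>1$ be a power of $\ell$, and let $g\in\Gamma'$ satisfy $NV_0\subset L(g)$.
\begin{enumerate}
\item For $s\in\GG$, we have $sy_g=y_{g'}$ with $L(g')=sL(g)$.
\item The number of all such $y_g$, counted with their degrees over $\QQ$, is
$\ll N^{20d^2n}$.
\item For fixed $\phi\in R$, we have $h(\phi(y_g))\ll\log N$.
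\item If $g\in P'$, then $\phi\in R_k$ has order $\geq T$ at $y_g$ if and only if the
germ $z\mapsto\phi(u_g\exp z)$ on $\mathcal F\otimes\CC_p$ vanishes to order $\geq T$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $L=L(g)$. By duality, $\pr_VL\subset N^{-1}V_0$. So $L$ is stable under the
elements of $\SL_2(\OO\otimes\ZZ_\ell)^2$ that are $\equiv1\bmod N^2$, and the
restriction of $\phi|g$ has level $mN^2$. For $g\in P'$, we have $b\in N^{-2}S_0$, so
its coefficients lie in $F'(\mu_{mN^2})$. Now Proposition \ref{hilb}(2) gives (1).
It also shows that $y_g$ is defined over $E(A[N^2],B[N^2])$, which has degree
$\ll N^{16d}$.

At $\ell$, the discriminant groups of $L\cap W$ and $L\cap V$ are isomorphic, of
order $\leq N^{8d}$. So $L\cap W$ has index $\leq N^{4d}$ in a self-dual lattice $W'$.
By finiteness of class numbers, we can move $W'$ into a fixed finite set using
$\Gamma'\cap\Spin(W)$. Then $NV_0\oplus(L\cap W)$ has the same index $\leq N^{8d}$ in
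$L$ and in $V_0\oplus W'$. A lattice of rank $t$ has at most $i^t$ sublattices, and at
most $i^t$ overlattices, of index $i$. So the number in (2) is
$\ll N^{16d^2(n+4)+24d}$, which suffices for large $n$.

After this normalisation, the denominators of $g$ are $N^{O(1)}$, and the same
holds in the spin representation. By Proposition \ref{hilb}(3), $y_g$ is evaluation
at $g\delta z_0\in\mathcal D$, where $z_0=\tau_Ax_1+\tau_Bx_2$ and
$\delta\in\SL_2(\OO)^2$. The abelian variety with period matrix $\iota(g\delta z_0)$
has an algebraic theta null point, so it is defined over $\Qb$. It has an isogeny of
degree $N^{O(1)}$ to the one with period matrix $\iota(z_0)$. Hence its Faltings
height is $O(\log N)$ \cite{Fa}, and so is the height of its theta null point
\cite[Corollary 1.3]{Pa}. Since $R$ is integral over $F'[\Theta]$, we obtain (3).

By Lemma \ref{ring}(1), we can choose $\theta_0,\dots,\theta_r$ such that
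$\theta_0\Delta^{k_0}$ is non-zero at $g\delta z_0$, and hence at $u_g$. Then (4)
follows from \eqref{cramer} by induction on $T$.
\end{proof}

\subsection{Spheres inside leaves}
The assumption $\LL_\sigma(A)=\LL_\sigma(B)$ enters only through the next lemma.
Let $I$ be the set of $\gamma\in\Gamma'\cap\Spin(W^+)$ with
$\gamma\xi\equiv\xi\bmod m$. For $\gamma\in I$, put
$w_\gamma=m^{-1}\pr_W(\gamma\xi)\in W_0\otimes\ZZ_p\cong\ZZ_p^{dn}$.

\begin{Lemma}\label{leaf}
Let $g\in\Gamma'$ and $\phi=\sum a_\mu\ee(\mu)\in R_k$. There is an analytic function
$\Phi$ on the closed polydisc of radius $p$ in $W_0\otimes\CC_p$, such that
\begin{enumerate}
\item $|\Phi|_p\leq\sup|a_\mu|_p$ and $|\Phi(0)|_p=|\phi(y_g)|_p$, and
\item if $\gamma\in I$ and $\phi$ has order $\geq T$ at $y_{g\gamma}$, then $\Phi$
vanishes to order $\geq T$ at $w_\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $g\in P'$. Put
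\[ x(w)=mw+\bigl(\sqrt{1-m^2Q(w)}-1\bigr)\xi,\qquad
 \Phi(w)=\phi\bigl(u_g\exp(\LL^-\alpha x(w))\bigr). \]
Since $\alpha$ is integral at $p$, the root and the exponentials converge as soon
as $\nu_p(m)$ is large in terms of $\Xi$ and $\LL^-$. Then (1) follows from
\eqref{value}.

An element $\gamma\in I$ fixes $e$, $e'$, and $\eta$, and
$\gamma\xi-\xi=x(w_\gamma)$. For $\mu\in\Xi$, the form
$\mu'=\mu\circ\alpha\circ(\gamma-1)$ vanishes on $F\eta$, so
$\mu'^{(2)}=-\mu'^{(1)}$. This element is $p$-adically small, and \eqref{ratio} gives
\[ u_{g\gamma}(\mu)/u_g(\mu)=q(\mu')=\exp\mu'(\LL^-\xi)
 =\exp\mu(\LL^-\alpha x(w_\gamma)). \]
Multiplication by $\LL^-$ maps into $\mathcal F\otimes\CC_p$, so (2) follows from
Proposition \ref{points}(4).
\end{proof}

\section{Lattice points on spheres}\label{lat}
In this section, we construct many $\gamma\in I$ such that $g\gamma$ has smaller
level than $g$. To iterate the construction, we must control the shape of
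$L(g)\cap W$.

\subsection{Types and frames}
The length of $x\in W^+$ is $|Q(x)|^{1/2}$. A lattice is \emph{$Y$-spanned} if its
vectors of length $\leq Y$ span it over $F$. Its covering radius is then $O(Y)$.

\begin{Definition}
Let $\Lambda\subset V_0\otimes\ZZ_\ell$ be a lattice. An element $g\in\Gamma'$ is of
\emph{type $(\Lambda,Y)$} if $\Lambda\subset L(g)\cap V\subset V_0$ at $\ell$, and
$L(g)\cap W$ is $Y$-spanned.
\end{Definition}

An \emph{$s$-frame of norm $\kappa$} is a family $v_1,\dots,v_s$ with
$(v_i,v_j)=\kappa\delta_{ij}$, where $\kappa\in\ZZ_{>0}$.

\begin{Lemma}\label{frame}
\begin{enumerate}
\item Suppose that a totally definite integral $\OO$-lattice contains $4s$
vectors of length $\leq H$ that are independent over $F$, where $H\geq2$. Then it
contains an $s$-frame of norm $\leq H^{c(F,s)}$.
\item There is a positive integer $c_F$ such that every totally positive element
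of $c_F\OO$ is a sum of $4d$ squares in $\OO$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (1), orthogonalise the vectors, clear denominators, and divide them into groups
of four. On each group, $Q(v)=t^2$ has a non-zero solution by Hasse--Minkowski. By
Raghavan's extension \cite{Rag} of Cassels' theorem on small zeros, it has an
integral solution of size polynomial in the coefficients. Now rescale the $s$
vectors $v$ such that $\sqrt\kappa$ is the product of the numbers $|\Nm t|$.

Modulo squares of units, the totally positive elements lie on a compact set of
rays. Finitely many simplicial cones spanned by squares
$t_1^2,\dots,t_d^2$ of integers cover this set. So (2) follows from Lagrange's theorem.
\end{proof}

\subsection{Lowering the level}
Put $\beta=20d^2+1$, and let $N$ be a large even power of $\ell$.

\begin{Proposition}\label{descent}
There are $\epsilon,c_1>0$, depending only on $F$, such that the following holds
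if $n$ is large in terms of $F$, and $N$ is large. Let $g$ be of type $(\Lambda,Y)$,
let $\nn\subset\OO$ be an ideal, let $a$ be an integer, and assume
\[ N^\beta V_0\subset\Lambda,\qquad N^{1/4}\leq Y\leq N^{1/2},\qquad
 N\mid\nn\mid N^\beta,\qquad p\leq p^a\leq N^\epsilon. \]
Then a proportion $\geq2^{-d}$ of the classes in $W_0/p^aW_0$ contain some
$w_\gamma$, $\gamma\in I$, such that $g\gamma$ is of type
$\bigl((\Lambda\cap U)\oplus\nn\xi,\ N^{c_1/n}Y\bigr)$.
\end{Proposition}

\begin{proof}
Put $L=L(g)$ and $L^+=L\cap W^+$. Since $L\cap V\subset V_0$, duality gives
$\xi\in\pr_VL$. Reducing a preimage of $\xi$ modulo $L\cap W$, we see that $L^+$ is
$O(Y)$-spanned. The ideal $\nn$ is principal. Choose a generator $\pi$, all of whose
conjugates have size $\asymp Z:=(\Nm\nn)^{1/d}$. We will find $z\in L^+$ with
$Q(z)=\pi^2$, and then $\gamma$ with $\gamma\xi=z/\pi$.

\emph{Step 1: a short frame.} Put $s_1=8\beta+2$ and $s=s_1+16d+1$. The lattice
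$L\cap W$ has covolume $\ll N^{4d\beta}$, and its minima are $\geq1$. By Minkowski's
second theorem, half of its minima are $\ll N^{8\beta/n}$. So it contains an
$s$-frame $v_1,\dots,v_s$ of norm $\kappa\leq N^{c/n}$, where $c$ depends only on $F$.
Let $\Pi$ be its span, and put $H=m\kappa p^a$.

We call a quantity \emph{small} if it is $\ll H^{c'}$ with $c'$ depending only on $F$.
Only finitely many such exponents occur below. Choosing first $\epsilon$ and then
$n$, we arrange that all small quantities are $o(N^{1/(8\beta)})$.

For a proportion $\geq2^{-d}$ of the classes $w\in W_0/p^aW_0$, the element $(w,v_1)$
generates the ideal $(W_0,v_1)$ at $p$. Fix a representative $w$ of such a class.
Then $(w,v_1)$ divides $\kappa$ at $p$.

\emph{Step 2: the component in $\Pi$.} We choose $t_1,\dots,t_s\in\OO$ with
\[ t_i\equiv\pi m(w,v_i)\bmod H\ \text{ at }p,\qquad
 t_i\equiv0\bmod H\ \text{ away from }p, \]
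as follows. We take $t_1$ small, and note that it divides $m\kappa$ at $p$. We take
$t_2$ small and $\equiv m\kappa\bmod m\kappa\Nm(t_1)$ away from $p$. Then $m\kappa$ is
an $\OO$-linear combination of $t_1$ and $t_2$. Reducing the coefficient of $t_2$
modulo $\Nm(t_1)$ makes both coefficients small. For $i>s_1$, we also take $t_i$
small. Finally, we take
\[ t_{i+2}=Z_0^i+O(H)\quad\text{at all real places},\qquad 1\leq i\leq8\beta, \]
where $Z_0=(c_0Z)^{1/(8\beta)}\leq N^{1/8}$. (This use of a geometric progression is
borrowed from the gadget vectors of lattice cryptography \cite{MP}.) Put
$z_\Pi=\kappa^{-1}\sum t_iv_i$. We fix the constant $0<c_0\leq1$ such that
$Q(z_\Pi)\leq\pi^2/2$ at all real places.

The $v_i$ with $i>s_1$ yield $16d$ independent small vectors orthogonal to $z_\Pi$.
So the lattice they generate contains a $4d$-frame $v'_1,\dots,v'_{4d}$ of small
norm $\kappa'$ that is orthogonal to $z_\Pi$.

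\emph{Step 3: local solutions.} For each $\qq$, we find $z_\qq\in L^+_\qq$ with
$Q(z_\qq)=\pi^2$ and $\pr_\Pi z_\qq=z_\Pi$.

Let $\qq\nmid m$. Then $z_\Pi\in L^+_\qq$. The form on $L\cap W$ has rank $\geq n-4$
modulo $\qq$, since its discriminant group needs at most four generators. So the
form on $L\cap W\cap\Pi^\perp$ has rank $\geq n-4-2s\geq3$ modulo $\qq$, and the
completion of this lattice contains isotropic vectors $h_1,h_2$ with $(h_1,h_2)=1$.
Take $z_\qq=z_\Pi+h_1+\frac12(\pi^2-Q(z_\Pi))h_2$, and note that $(z_\qq,h_2)=1$.

Let $\qq\mid m$. Put $w_\qq=z_\Pi$ if $\qq\nmid p$, and
$w_\qq=z_\Pi+(1-\pr_\Pi)(\pi mw)$ if $\qq\mid p$. Then $w_\qq\in mW_{0,\qq}$, and in the
second case $w_\qq\equiv\pi mw\bmod mp^a$. Take
$z_\qq=w_\qq+\pi\sqrt{1-Q(w_\qq)/\pi^2}\,\xi$, which is $\equiv\pi\xi\bmod m$.

\emph{Step 4: a global solution.} Put $H'=c_F\kappa'(m\ell p^a)^2$, which is small.
By Step 3, the fibre of $\pr_\Pi:L^+\to\Pi$ over $z_\Pi$ is non-empty. It is a coset
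of $L^+\cap\Pi^\perp$. This lattice contains $\kappa(1-\pr_\Pi)L^+$ and is therefore
$O(\kappa Y)$-spanned. By the Chinese remainder theorem, the fibre contains a $z'$
with $z'\equiv z_\qq\bmod H'$ for all $\qq$, such that $z'-z_\Pi$ has length
$O(H'\kappa Y)=o(Z)$. Then $\pi^2-Q(z')$ is totally positive and divisible by $H'$.
By Lemma \ref{frame}(2), it equals $\kappa'(m\ell p^a)^2\sum b_i^2$ with
$b_1,\dots,b_{4d}\in\OO$. We put
\[ z=z'+m\ell p^a\textstyle\sum b_iv_i'. \]
Then $Q(z)=\pi^2$, and $z\equiv z_\qq\bmod m\ell p^a$ for all $\qq$. In particular,
$(z,L^+)=\OO$. Moreover, $(z,v_i)=t_i$ for $i\leq s_1$.

\emph{Step 5: the orthogonal complement.} Let $x\in L^+$ have length $O(Y)$, so that
$|(z,x)|\ll ZY$. Divide $(z,x)$ with remainder by $t_{s_1},\dots,t_3$ in turn. The
quotients are $O(Y)$, and the last remainder is $O(Z_0)$. After multiplication by
$m\kappa$, this remainder is a combination of $t_1$ and $t_2$ with coefficients
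$O(Y)$. We obtain a vector
\[ m\kappa x-\textstyle\sum_{i\leq s_1}a_iv_i\in L^+\cap z^\perp
 \quad\text{of length }O(\kappa^{3/2}Y). \]
These vectors span $z^\perp$ modulo $z^\perp\cap\langle v_1,\dots,v_{s_1}\rangle$. To
span the latter space, take $t_1v_2-t_2v_1$, and apply the same procedure to $x=v_i$
for $3\leq i\leq s_1$, using only the $t_j$ with $j<i$. Thus $L^+\cap z^\perp$ is
$N^{c_1/n}Y$-spanned, with $c_1=2c$.

\emph{Step 6: conclusion.} By Witt's theorem, some element of $\mathrm{SO}(W^+)$
maps $\xi$ to $z/\pi$. We can make its spinor norm trivial, because every totally
positive number is a spinor norm of $W$. So the $\gamma\in\Spin(W^+)(F)$ with
$\gamma\xi=z/\pi$ form a coset of $\Spin(W)(F)$. By the choice of $m$, the same
equation is solvable in $\KK_\qq\cap\Spin(W^+)$ for every $\qq\nmid\ell$. Since $W$ is
isotropic at $\ell$, strong approximation gives a solution $\gamma\in I$. It
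satisfies $w_\gamma\equiv w\bmod p^a$.

We have $L(g\gamma)\cap W=\gamma^{-1}(L^+\cap z^\perp)$, which was treated in Step 5.
If $u+tz\in L$ with $u\in U$, then pairing with $L^+$ shows that $t$ is integral at
$\ell$. Hence $L(g\gamma)\cap V=(L\cap U)\oplus\nn\xi$ at $\ell$, and $g\gamma$ has the
stated type.
\end{proof}

\subsection{Translates of high level}
For $b\in mS_0$, let $g_b\in P'$ be the element $z\mapsto(z+b)/N^\beta$, composed of
a translation and a diagonal element of $\SL_2^2$.

\begin{Lemma}\label{top}
Let $n>5\beta$, and let $N$ be large. Then $g_b$ is of type $(N^\beta V_0,N^{1/4})$
for at least half of the classes $b\in mS_0/N^\beta mS_0$.
\end{Lemma}

\begin{proof}
For $t,t'\in F$ and $z\in S$, we have
\[ g_b(te+t'e'+z)=N^{-\beta}\bigl(t+2(z,b)+t'Q(b)\bigr)e+N^\beta t'e'+z+t'b. \]
For a proportion $(1-\ell^{-n})^d>3/4$ of the classes, $b_W=\pr_Wb$ is primitive at
$\ell$. For these, the formula gives $N^\beta V_0\subset L(g_b)\cap V\subset V_0$.

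The dual of $L(g_b)\cap W$ is $W_0+\OO N^{-\beta}b_W$. By Mahler's transference
theorem, it suffices to show that for most $b$, it has no non-zero vector of length
$<N^{-1/5}$. Such a vector is congruent to $tb_W$ for a non-zero
$t\in N^{-\beta}\OO/\OO$. If $\mathfrak t$ is the denominator of $t$, then its
coordinates lie in $\mathfrak t^{-1}$, which forces $\Nm\mathfrak t>N^{d/5}$. For
such a $t$, the coordinates of $tb_W$ are independent and uniformly distributed in
$\mathfrak t^{-1}/\OO$. Distinct elements of $\mathfrak t^{-1}$ are at least
$(\Nm\mathfrak t)^{-1/d}$ apart. So each coordinate is within $N^{-1/5}$ of zero with
probability $O(N^{-d/5})$. Summing over $t$, the proportion of bad $b$ is
$O(N^{d\beta-dn/5})=o(1)$.
\end{proof}

\section{The transcendence argument}\label{proof}
We now prove Theorem \ref{main}. Choose an integer $c_2\geq7d/\epsilon$, and put
$J=4dc_2(\beta-1)$. These numbers depend only on $F$. We fix $n\geq4Jc_1$, large
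enough for the previous two sections. Let $M$ be an even power of $\ell$ that tends
to infinity, and put
\[ N=M^{c_2},\qquad k=N^{20d^2}=N^{\beta-1}. \]

\subsection{A chain of lattices}
For $\lambda\mid\ell$, the lattice $V_{0,\lambda}=\mathrm{Mat}_2(\ZZ_\ell)$ has an
orthonormal basis. Starting from $\Lambda_0=NV_0$, multiply the four basis vectors at
one $\lambda$ by $M$, one at a time. Then pass to the next $\lambda$, and continue
cyclically. This gives
\[ NV_0=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_J=N^\beta V_0. \]
Put $Y_j=N^{1/4+(J-j)c_1/n}\leq N^{1/2}$. Let $\mathcal S_j$ be the set of all $y_g$,
where $g$ is of type $(s\Lambda_j,Y_j)$ for some $s\in\GG$. By Proposition
\ref{points}(1), it is stable under $\GG$.

\subsection{The auxiliary form}
We look for a primitive homogeneous polynomial $P$ over $\ZZ$ of degree $k$, such
that $\Psi=P(\vartheta_0,\dots,\vartheta_r)$ has order $\geq(J+1)k$ on $\mathcal S_0$.
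There are $\gg k^r$ unknowns. By Proposition \ref{points}(4), the conditions
$D\Psi(y)=0$ at one point $y$ have rank $\ll k^{r-n-2}$. We select a basis among them.
Counted with degrees, this leaves $\ll N^{20d^2n}k^{r-n-2}=k^{r-2}$ conditions.

Fix homogeneous generators of $R$. A product of $O(k)$ basic derivations, applied
to a monomial of degree $k$ in the $\vartheta_i$, gives a polynomial in these
generators. It has degree $O(k)$, and its coefficients have size $k^{O(k)}$ and a
common denominator $e^{O(k)}$. By Proposition \ref{points}(3), our conditions have
height $O(k\log N)$. So Siegel's lemma \cite[\S2.9]{BG} provides a $P$ of height
$O(k\log N)$.

Let $\phi=D\Psi=\sum a_\mu\ee(\mu)$, where $D$ is a product of at most $(J+1)k$ basic
derivations. The same estimates give, for all $j$ and $y\in\mathcal S_j$,
\begin{equation}\label{bounds}
 h(\phi(y))\ll k\log N,\qquad \sup|a_\mu|_p\leq e^{O(k)}.
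\end{equation}

\subsection{Extrapolation}
\begin{Proposition}\label{extra}
For large $M$ and $0\leq j\leq J$, the form $\Psi$ has order $\geq(J+1-j)k$ on
$\mathcal S_j$.
\end{Proposition}

\begin{proof}
We use induction, and assume $j\geq1$. The group $\SL_2(\ZZ_\ell)$ is transitive on
the vectors of norm one in $V_{0,\lambda}$. So by Lemma \ref{big}, some $s_0\in\GG$
moves the basis vector that is rescaled in the $j$-th step to $\xi$. At the other
primes above $\ell$, the lattices $\Lambda_{j-1}$ and $\Lambda_j$ are the same multiple
of $V_0$. Hence, with $\Lambda=s_0\Lambda_j$,
\[ s_0\Lambda_{j-1}=(\Lambda\cap U)\oplus\nn\xi
 \quad\text{for an ideal $\nn$ with }N\mid\nn\mid N^\beta. \]
Let $\phi=D\Psi$, where $D$ is a product of fewer than $(J+1-j)k$ basic derivations.
By induction, $\phi$ has order $\geq k$ on $\mathcal S_{j-1}$. By Galois conjugation,
it suffices to prove that $\phi(y_g)=0$ for every $g$ of type $(\Lambda,Y_j)$.

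Let $p^a$ be the largest power of $p$ that is $\leq N^\epsilon$, so that
$p^a\gg M^{7d}$. By Proposition \ref{descent}, a proportion $\geq2^{-d}$ of the classes
modulo $p^a$ contain a $w_\gamma$ with $y_{g\gamma}\in\mathcal S_{j-1}$. Lemmas
\ref{leaf} and \ref{schwarz}, together with \eqref{bounds}, give
\begin{equation}\label{small}
 -\log|\phi(y_g)|_p\gg kM^{7d}.
\end{equation}

Let $\GG(M)\subset\GG$ be the subgroup that fixes $A[M]$ and $B[M]$. It is normal in
$G_E$, it has index $\leq M^{6d}$ in $\GG$, and it preserves $\Lambda$. So
\eqref{small} also holds for $s(\phi(y_g))$ if $s\in\GG(M)$. The decomposition group
$G_p\subset G_E$ of our embedding into $\Qb_p$ preserves $|\cdot|_p$. So the same is
true for all $s\in G_p\,\GG(M)$. This subgroup has index $\ll M^{6d}$ in $G_E$, because
the $\ell$-adic cyclotomic character has open image on $G_p$.

If $\phi(y_g)\neq0$, then the places above $p$ contribute $\gg kM^d$ to the height of
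its inverse. This contradicts \eqref{bounds}, since $\log N=c_2\log M$.
\end{proof}

\subsection{The contradiction}
Write $\Psi=\sum a_\mu\ee(\mu)$ with $a_\mu\in\ZZ$. By Lemma \ref{ring}(2), the
monomials of degree $k$ in the $\vartheta_i$ have distinct leading exponents. Among
those whose coefficient in $P$ is prime to $p$, take a leading exponent $\mu$ with
$\mu(\eta)$ minimal. Then $p\nmid a_\mu$ and $\mu(\eta)\ll k$. Now consider
\[ \Psi(u_{g_b})=\sum_\mu a_\mu\,q(\mu/N^\beta)\,\ee(\mu(b)/N^\beta). \]
Its terms have valuation $\nu_p(a_\mu)+\mu(\eta)/N^\beta$, independently of $b$. Those
of minimal valuation satisfy $\mu(\eta)\ll k$. Since $\mu\geq0$ on $C$, all their
coordinates with respect to a basis of $mS_0$ are $O(k)$.

Divide by one such term and reduce modulo the maximal ideal. We obtain a non-zero
Laurent polynomial of degree $O(k)$ in $r$ variables over $\overline{\mathbb F}_p$. As
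$b$ varies, it is evaluated at all $r$-tuples of $N^\beta$-th roots of unity. By the
Schwartz--Zippel lemma, it vanishes for a proportion $O(k/N^\beta)=O(1/N)$ of them.
But by Lemma \ref{top} and Proposition \ref{extra} with $j=J$, it vanishes for at
least half of them. This proves Theorem \ref{main}. \qed

\section{Tate classes and newforms}\label{app}
We now deduce the remaining results of the introduction.

\subsection{Raskind's conjecture}
\begin{Proposition}\label{centre}
Let $A$ be a totally degenerate abelian variety of $\GL_2$-type over $\Qb$. Then there
is a product of totally real fields $Z\subset\End(X_A)$, such that
\[ \End(A)\otimes\QQ=\End_Z(X_A)\quad\text{and}\quad Z\otimes\Qb_p=\Qb_p[\LL(A)]. \]
\end{Proposition}

\begin{proof}
Write $\LL(A)=\sum z_i\otimes c_i$ with $z_i\in\End(X_A)$ and with $c_i\in\Qb_p$ linearly
independent over $\QQ$. Let $Z$ be the algebra generated by the $z_i$. The first
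equality is \eqref{gl}. A commutative semi-simple subalgebra of $\End(A)\otimes\QQ$ of
dimension $\dim A$ is its own commutant in $\End(X_A)$, so it contains $Z$. A
polarisation makes the period pairing symmetric, with positive definite valuation.
The $z_i$ are self-adjoint for this inner product. So $Z$ is a product of totally
real fields.

Suppose that $\sigma_1,\sigma_2:Z\to\Qb$ agree on $\LL(A)$, and let $F\subset\Qb$ be
generated by their images. A line in $X_A$ over the factor of $Z$ belonging to
$\sigma_j$ defines an abelian subvariety with real multiplication. Extending its
coefficients along $\sigma_j$, we obtain a variety $A_j$ over $\Qb$ with real
multiplication by $F$ and with $\LL(A_j)=\sum\sigma_j(z_i)\otimes c_i$. These two
invariants agree at the inclusion $F\subset\Qb$. By Theorem \ref{main}, they are
equal, and thus $\sigma_1=\sigma_2$. This gives the second equality.
\end{proof}

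\begin{Theorem}\label{tate}
Let $A$ and $B$ be totally degenerate abelian varieties of $\GL_2$-type over $K$
that are definable over $\Qb$. Then \eqref{hom} is bijective. If $X$ is a product of
such abelian varieties and of curves with such Jacobians, then \eqref{cyc} is
surjective for all $i$.
\end{Theorem}

\begin{proof}
We may enlarge $K$, since both claims descend by taking traces and since the
cokernel of \eqref{hom} is torsion free. So assume that all uniformisations are
split. By Proposition \ref{centre} for $A\times B$, an endomorphism of
$X_{A\times B}\otimes\QQ_p$ commutes with $\LL(A\times B)$ if and only if it commutes
with $Z$. By \eqref{gl} and its $\QQ_p$-version, this proves the first claim. Applied
to $A$ and its dual, it gives the surjectivity of \eqref{cyc} for $X=A$ and $i=1$.

Let $\mathsf n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and let $\LL$
be the transpose of $\LL(A)$. By \cite[Theorem 4.12]{GL}, the filtered
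$(\varphi,N)$-module of $H^1(A)$ comes from $X_A^\vee\otimes\QQ_p^2$, with
$\varphi=1\otimes\mathrm{diag}(1,p)$ and $N=1\otimes\mathsf n$. Its Hodge filtration is
the image of the slope filtration under $\exp(\pm\LL\otimes\mathsf n)$. So the target
of \eqref{cyc} consists of the elements of $\bigwedge^{2i}(X_A^\vee\otimes\QQ_p^2)$ of
$\mathfrak{sl}_2$-weight zero that are killed by $1\otimes\mathsf n$ and by
$\LL\otimes\mathsf n$.

The annihilator of such an element contains $1\otimes\mathfrak{sl}_2$. Taking brackets,
it contains $\Qb_p[\LL]\otimes\mathfrak{sl}_2$. By Proposition \ref{centre}, the
Galois-invariant classes are therefore exactly the invariants of
$Z\otimes\mathfrak{sl}_2$. By the first fundamental theorem of invariant theory for
$\SL_2$, this algebra is generated in degree two. This settles the case $X=A$.

In general, each K\"unneth component of the cohomology of $X$ is the isomorphic image
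of a direct summand of the cohomology of its Albanese variety, multiplied by point
classes of curves. So the general case follows.
\end{proof}

\begin{Remark}\label{sharp}
Let $F$ be real quadratic with $p$ split, and choose $\LL(A),\LL(B)\in F\otimes\QQ_p$
that agree in exactly one component. Then \eqref{hom} is not surjective, so
definability over $\Qb$ is needed. Next, suppose that $A$ has a split uniformisation
over $K=\QQ_p$. Then $\LL(A)$ is itself a Galois-equivariant endomorphism. If
\eqref{hom} is surjective for $B=A$, then the $z_i$ above commute, and $A$ is of
$\GL_2$-type. So for such varieties coming from number fields, \eqref{hom} with $B=A$
is surjective \emph{if and only if} $A$ is of $\GL_2$-type.
\end{Remark}

\subsection{Newforms}
For $f\in\mathcal N_p$, the abelian variety $A_f$ over $\QQ$ has toric reduction at
$p$. The invariant $\LL(f)$ is the eigenvalue of $\LL(A_f)$ on the line where the
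Hecke operators act as they do on $f$ \cite[Chapter II]{MTT}.

\begin{Theorem}\label{forms}
Let $f,f_1,f_2\in\mathcal N_p$.
\begin{enumerate}
\item $\LL(f_1)=\LL(f_2)$ if and only if $f_2$ is a twist of $f_1$.
\item $\QQ_p(\LL(f))$ is generated over $\QQ_p$ by the numbers $a_n^2/\varepsilon(n)$,
with $n$ prime to the level.
\item The $f$ with $\LL(f)=0$ form at most one twist class, and for them all numbers
in {\rm(2)} lie in $\QQ_p$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose that $\LL(f_1)=\LL(f_2)$. An isomorphism between the two eigenlines, extended
by zero, then commutes with $\LL(A_{f_1}\times A_{f_2})$. By Proposition \ref{centre},
it lies in $\Hom_{\Qb}(A_{f_1},A_{f_2})\otimes\Qb_p$. So the $p$-adic Galois
representations of $f_1$ and $f_2$ are isomorphic on an open normal subgroup of
$G_\QQ$. They are irreducible there, as in Lemma \ref{big}, and hence they differ by a
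character of finite order. Conversely, twists have isomorphic representations over a
finite extension of $\QQ_p$, and thus the same $\LL$-invariant. This proves (1).

For $s\in G_{\QQ_p}$, we have $\LL(f^s)=s\LL(f)$. So $s$ fixes $\LL(f)$ if and only if
$f^s$ is a twist of $f$. This holds if and only if the two adjoint representations
have the same traces, which gives (2). Claim (3) follows from (1) and (2).
\end{proof}

\end{document}
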